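\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\Proof{\medskip\noindent{\it Proof --- }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\def\la{\lambda}\def\ka{\kappa}\def\eps{\epsilon}\def\om{\omega}\def\de{\delta}
\def\dd{\mathrm d}\def\R{\mathbb R}\def\bm{{\mathbf m}}\def\LL{\mathfrak L}
\def\sinc{\operatorname{sinc}}\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\newcommand{\ex}[1]{\mathrm e^{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf The complete long-time and large-distance expansion\\[1mm]
of the two-point functions of the\\[2mm] non-linear Schr\"odinger model}

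\vspace{25pt}
{\bf Abstract}\\[3mm]
\parbox{13cm}{\small We prove that the zero-temperature two-point functions of the density and of
the fields in the repulsive non-linear Schr\"odinger (Lieb--Liniger) model have a thermodynamic
limit. We then show that, in real time and at any value of the coupling, they admit a pointwise
asymptotic expansion to all orders along every space-time ray, with finitely many exceptions. The
expansion contains all the conformal harmonics and all those generated by saddle-points. Its
exponents and amplitudes are the ones conjectured by Kozlowski and Terras and by Kitanine,
Kozlowski, Maillet, Slavnov and Terras. No hypothesis on the convergence of a series is needed.}
\end{center}

\section{Introduction}

The spectrum of the quantum non-linear Schr\"odinger model has been known since the work of Lieb
and Liniger \cite{LL}. Its ground state correlation functions are much harder to reach. Luttinger
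liquid theory \cite{Hal} and conformal field theory \cite{BIK} predict that they decay as a sum of
oscillating power laws, with exponents that depend continuously on the coupling $c$. In real time
this prediction is incomplete. Excitations far from the Fermi boundary contribute as well, as soon
as their velocity equals $x/t$.

At $c=\infty$ the model is equivalent to free fermions. The correlators are then Fredholm
determinants \cite{KS}, and Riemann--Hilbert methods give their asymptotics; see \cite{IIKV} and,
for recent progress, \cite{GKM}. In order to reach finite $c$, Kozlowski \cite{K} introduced the
time-dependent generalized sine kernel and expanded its determinant into the Natte series. By
deforming that series, Kozlowski and Terras \cite{KT} obtained the leading asymptotics of the
density correlator, and Kozlowski \cite{K2} those of the reduced density matrix. Kitanine,
Kozlowski, Maillet, Slavnov and Terras \cite{KKMST} then found the leading term of every harmonic by
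summing restricted classes of form factors. These derivations assume that certain series converge,
or that certain contributions can be discarded in the thermodynamic limit. The rigorous results on
critical interacting models that we know of, such as \cite{BFM,DKLM}, concern lattice models in
Euclidean space-time, where saddle-points play no role.

This article has two main results. The first is the existence of the thermodynamic limit of the
three dynamical two-point functions. The second is their complete asymptotic expansion, for all
$c>0$ and all densities. It proves the long-time formulae of \cite{KT,K2,KKMST} and extends them to all
orders. In other words, the structure found in \cite{K} for a Fredholm determinant persists in the
interacting model.

Several ingredients come from the works just quoted. The reduction to free fermions by freezing the
shift function is the idea of \cite{KT,K2}, and the frozen sum is computed as in \cite{KS}. The
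splitting of a form factor into a Cauchy determinant and a Fredholm determinant goes back to
\cite{Sl2,K3}. The use of the identity of Kerov, Olshanski and Vershik \cite{KOV} at the Fermi
boundaries is due to \cite{KKMST}. What we add is the control of all remainders, which rests on
three observations.
\begin{itemize}
\item Nested commutators with the transfer matrix show that strongly excited states have a very
small total weight.
\item At distance $\tau$, the infinite system may be replaced by one with
$N=\exp((\log\tau)^{C})$ particles. At this size, the crudest bounds on form factors are
outweighed by oscillations.
\item The zeroes of $\sin\pi F$, with $F$ the shift function, are avoided by a small complex
Galilean boost. The boost is removed afterwards by subharmonicity.
\end{itemize}

The paper is organized as follows. Section \ref{s:res} states the results. Section \ref{s:ff}
brings the form factors to a normal form, and section \ref{s:frozen} controls the dependence on the
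volume. The form factors are factorized in section \ref{s:fact}. We localize the form factor sum in
section \ref{s:loc} and expand it in section \ref{s:exp}. Appendix \ref{a:tail} contains the
commutator estimate and appendix \ref{a:el} three elementary lemmas.

\section{The model and the main results}\label{s:res}

\subsection{The model}

Fix $c>0$ and a density $D>0$. We consider
$H=\int_0^L(\partial\Psi^\dagger\partial\Psi+c\Psi^\dagger\Psi^\dagger\Psi\Psi)\,\dd x$ on a circle
of length $L=N/D$. Put $\theta(\la)=2\arctan(\la/c)$ and $K=\theta'$. For each finite
$I\subset\mathbb Z$, the Bethe equations
\begin{equation}
\xi_I(\mu_a)=a\quad(a\in I),\qquad
\xi_I(\om)=\frac1{2\pi}\Big(L\om+\sum_{b\in I}\theta(\om-\mu_b)\Big)+\frac{|I|+1}2 ,
\end{equation}
have a unique real solution. The associated normalized eigenvectors $|I\rangle$ form an orthonormal
basis \cite{Do}. The $N$-particle ground state is $I_0=\{1,\dots,N\}$. We write $\la_j$ for its
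roots and $\xi=\xi_{I_0}$.

The dressing $f^{\rm dr}$ of a function $f$ solves
$f^{\rm dr}(\la)-\frac1{2\pi}\int_{-q}^qK(\la-\mu)f^{\rm dr}(\mu)\dd\mu=f(\la)$. As usual \cite{KBI},
\[
Z=1^{\rm dr},\qquad p(\la)=\int_0^\la Z,\qquad e=(\la^2-h_0)^{\rm dr},\qquad
\phi(\cdot,\mu)=\tfrac1{2\pi}\theta(\cdot-\mu)^{\rm dr}.
\]
The Fermi boundary $q$ and the chemical potential $h_0$ are fixed by $p(q)=p_F=\pi D$ and
$e(\pm q)=0$. One has $Z\ge1$, and $e'(\la)\ge2\la$ for $\la\geq0$. We set $v=e'/p'$, $v_F=v(q)$ and
$\mc Z=Z(q)$.

Let $\mc O$ be $\Psi$, $\Psi^\dagger\Psi-D$ or $\Psi^\dagger$. It changes the number of particles by
$\eps=-1$, $0$ or $1$ respectively. The two-point function
$\langle\mc O^\dagger(x,t)\mc O(0,0)\rangle$ is the distribution
\begin{equation}\label{GN}
G_N(x,t)=\sum_{|I|=N+\eps}W_I\,\ex{ixP_I-itE_I},\qquad W_I=|\langle I|\mc O(0)|I_0\rangle|^2 ,
\end{equation}
where $P_I=\sum\mu_a$ and $E_I=\sum\mu_a^2-\sum\la_j^2-\eps h_0$.

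\subsection{The main results}

\begin{theorem}\label{t:lim}
As $N\to\infty$, $G_N$ converges in $\mc S'(\R^2)$ and $G_N(\cdot,0)$ converges in $\mc S'(\R)$. The
limits $G$ and $G(\cdot,0)$ are continuous functions on $\{t\ne0\}$ and on $\{x\neq0\}$ respectively.
\end{theorem}

We study $G$ along a ray $(x,t)=\tau(x_0,t_0)$, $\tau\to+\infty$. The ray is \emph{admissible} if
$t_0=0\neq x_0$, or if $x_0/t_0$ is neither $\pm v_F$ nor a critical value of $v$. Since $v$ is
analytic and $v'\to2$ at infinity, this excludes finitely many rays. The \emph{saddle-points}
$\om_i$ are the real solutions of $v(\om)=x_0/t_0$. There are none if $t_0=0$.

A \emph{sector} is a family of integers $\bm=(\ell_+,\ell_-,n_1,n_2,\dots)$ with sum $\eps$, such
that $n_i\ge0$ if $|\om_i|>q$ and $n_i\le0$ if $|\om_i|<q$. For a signed measure $\ka$ let
\begin{equation}
F[\ka]=-\int\big(\phi(\cdot,\mu)+Z/2\big)\,\dd\ka(\mu).
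\end{equation}
With $\ka_\bm=\ell_+\de_q+\ell_-\de_{-q}+\sum n_i\de_{\om_i}$, define
\begin{gather}
f_\pm=\ell_\pm\pm F[\ka_\bm](\pm q),\qquad
\Delta_\bm=f_+^2+f_-^2+\tfrac12\sum n_i^2,\notag\\
P_\bm=\int(p-p_F)\dd\ka_\bm,\qquad E_\bm=\int e\,\dd\ka_\bm,\notag\\
\mc T_\bm=\frac{\ex{ixP_\bm-itE_\bm}}{[-i(x-v_Ft)]^{f_+^2}\,[i(x+v_Ft)]^{f_-^2}}
\prod_i\frac{(2\pi)^{|n_i|/2}}{\prod_{j<|n_i|}j!}
\Big(\frac{i\,\mathrm{sgn}(n_i)\,t\,v'(\om_i)}{p'(\om_i)}\Big)^{-n_i^2/2}.\label{Tm}
\end{gather}
Powers are principal, and $|\mc T_\bm|$ is proportional to $\tau^{-\Delta_\bm}$. Finally, let $I_\bm$
be obtained from $\{1-\ell_-,\dots,N+\ell_+\}$ by adding (if $n_i>0$) or removing (if $n_i<0$) the
$|n_i|$ integers nearest to $\xi(\om_i)$.

\begin{theorem}\label{t:main}
Let $c,D>0$ and fix an admissible ray. For every sector, the limit
\begin{equation}\label{Am}
\mc A_\bm=\lim_{N\to\infty}(L/2\pi)^{f_+^2+f_-^2+\sum n_i^2}\;W_{I_\bm}
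\end{equation}
exists. There are polynomials $p_{\bm,k}$ of degree at most $2k+2$ such that
\begin{equation}\label{main}
G(x,t)\sim\sum_\bm\mc T_\bm(x,t)\Big\{\mc A_\bm+\sum_{k\ge1}\frac{p_{\bm,k}(\log\tau)}{\tau^k}\Big\}.
\end{equation}
For the density, the term $\bm=0$ is to be read as
\begin{equation}\label{zero}
-\frac{\mc Z^2}{2\pi^2}\,\frac{x^2+v_F^2t^2}{(x^2-v_F^2t^2)^2}
+\sum_{k\ge3}\frac{p_{0,k}(\log\tau)}{\tau^k}.
\end{equation}
More precisely, for each $M$ only finitely many terms have $\Delta_\bm+k\le M$, and their sum differs
from $G$ by $O(\tau^{-M})$.
\end{theorem}

\begin{cor}\label{c:dom}
Fix $D$ and a ray with $t_0\neq0$ and $x_0/t_0\ne\pm2\pi D$. For $c$ large, the ray is admissible and
has one saddle-point. For the density, the two sectors with $|n_1|=|\ell_+|+|\ell_-|=1$ satisfy
$\Delta_\bm\to3/2$ and $\mc A_\bm\to1/4\pi^2$ as $c\to\infty$. Hence, at large finite $c$, their
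contributions decay more slowly than all the conformal terms.
\end{cor}

\subsection{Notations}
\begin{itemize}
\item $C$ denotes large constants, which may change from line to line. They depend on $c$, $D$, the
ray and, when it is fixed, the sector.
\item The norm of a signed measure is $\|\ka\|=\sup\{|\int f\dd\ka|:\ |f|,|f'|\le1\}$.
\item $f[x,y]=(f(x)-f(y))/(x-y)$ and $\sinc u=\sin(\pi u)/\pi u$.
\item A function is \emph{Gevrey at scale} $w$ if $|f^{(k)}|\le C^{k+1}k!^2w^{-k}$ for all $k$. We
fix an even function $\chi$, Gevrey at scale $1$, with
$\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$.
\end{itemize}

\subsection{Several remarks}
\begin{itemize}
\item One has $Z=1+\phi(\cdot,-q)-\phi(\cdot,q)$ and $\mc Z^{-1}=1+\phi(-q,q)-\phi(q,q)$
\cite{KS2}. When all $n_i$ vanish this gives $f_\pm=\eps/2\mc Z\mp\ell_-\mc Z$. These are the
conformal exponents, and at $t=0$ one obtains Haldane's series.
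\item For the density, the sectors $\bm=0$, $\ell_+=-\ell_-=\pm1$ and those of corollary
\ref{c:dom} give the formula of \cite{KT}. Expressions for the limits \eqref{Am} as Fredholm
determinants can be found in \cite{KT,K2,KKMST}.
\item It is believed that $v'>0$, and this is assumed in \cite{KKMST}. Only the light cone is then
excluded. We do not use this property. The autocorrelation ray $x=0$ is always admissible.
\item We make no claim on the excluded rays, nor on uniformity in the direction of the ray. We do
not prove that every $\mc A_\bm$ is non-zero.
\end{itemize}

\section{Bethe roots and form factors}\label{s:ff}

\subsection{Particles and holes}

The coordinate $z=\frac12+p(\la)/2p_F$ maps $[-q,q]$ onto $[0,1]$. We do not distinguish between a
function or measure in $\la$ and its transport to $z$. Put $h=1/N$ and $z_a=h(a-\frac12)$. The
\emph{excitations} of $I$ are its particles $a\in I\setminus I_0$, for which $\varsigma_a=1$, and its
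holes $a\in I_0\setminus I$, for which $\varsigma_a=-1$. Let $n=n(I)$ be their number, and set
\[
\ka_I=\sum\varsigma_a\de_{z_a},\qquad T=T(I)=1+\|\ka_I\|,\qquad
\sigma_I=\sum\de_{\mu_a}-\sum\de_{\la_j}.
\]
Let $g_1=z(z-1)/(1+z(z-1))$ and $g_2=\arctan z$. The integral $\int g_1\dd\ka_I$ is comparable to
$\sum\min(1,\mathrm{dist}(z_a,\{0,1\}))$. Up to an error of that size, $\int g_2\dd\ka_I$ determines
the charges at $0$ and $1$. Hence
\begin{equation}\label{Tg}
T\asymp1+\Big|\int g_1\dd\ka_I\Big|+\Big|\int g_2\dd\ka_I\Big|.
\end{equation}

Suppose that $L\mu_a+\sum_b\theta(\mu_a-\mu_b)=r_a$, and that $\mu'_a$ solve the same system with
$r'_a$. Looking at an index where $\mu_a-\mu'_a$ is extremal, one finds
\begin{equation}\label{comp}
\max|\mu_a-\mu_a'|\le L^{-1}\max|r_a-r_a'| .
\end{equation}
The points $z_j$ solve the ground state equations up to $O(1)$. Therefore $h(\xi-\frac12)=z+O(h)$ on a
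strip around $\R$. The points $\xi^{-1}(a)$, $a\in I$, solve the equations of $I$ up to $O(T)$.
Therefore $\mu_a-\xi^{-1}(a)=O(Th)$ and $\|\sigma_I\|\le CT$.

The shift function $F_I=\xi-\xi_I=-\frac\eps2-\frac1{2\pi}\int\theta(\cdot-y)\dd\sigma_I(y)$ satisfies
$\xi(\mu_a)-a=F_I(\mu_a)$. This gives the converse bound $T\le C(1+\|\sigma_I\|)$. By Taylor's formula
it also gives
\begin{equation}\label{sigma}
\int f\dd\sigma_I=\int f\dd\ka_I+\int_{-q}^qf'F_I\,\dd\la+O(T^2h)
\end{equation}
when $f'$, $f''$, $f'''$ are bounded. Take $f=\theta(\om-\cdot)$, and then $f=\la^2$. If all
$|z_a|\le X$, we obtain
\begin{equation}\label{FPE}
F_I=F[\ka_I]+O(T^2h),\quad E_I=\int e\,\dd\ka_I+O(T^2Xh),\quad
P_I=\int(p-p_F)\dd\ka_I-\frac{\pi\eps^2}L .
\end{equation}
The first estimate holds on a strip, and the last formula is the sum of the Bethe equations. We write
$\sigma[\ka]=\ka-(F[\ka]\mathbf 1_{[-q,q]})'$ for the distribution that appears in \eqref{sigma}.

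The next estimate is proved in appendix \ref{a:tail}. Put $\widetilde W_I=W_I$ for the fields and
$\widetilde W_I=W_I/P_I^2$ for the density. In the latter case $W_I=0$ when $P_I=0$, and we then set
$\widetilde W_I=0$.

\begin{prop}\label{p:tail}
One has $E_I\ge-C$. The quantities $T(I)$ and $\max|\mu_a|$ are bounded in terms of $|P_I|+E_I$, and
$\max|\mu_a|$ is bounded in terms of $E_I$ alone. For $Y\ge C$,
\[
\limsup_{N\to\infty}\sum_{T(I)>Y}\widetilde W_I\le\exp(-Y^{1/20}).
\]
\end{prop}

\subsection{The normal form}

We boost the excited state, setting $\mu_a^s=\mu_a+2\pi s/L$, $\xi_I^s=\xi_I(\cdot-2\pi s/L)$ and
$F_I^s=\xi-\xi_I^s$. For a function $F$, define
\begin{equation}
\ms m_F(\nu,\la)=\frac{c}{(\nu-\la)^2+c^2}\Big(\frac{c\sin\pi F}{\nu-\la}-\cos\pi F\Big),
\end{equation}
where $F$ is evaluated at $\nu$ if $\eps\le0$ and at $\la$ if $\eps=1$. Let $\mc S_I(s)$ be the
determinant of the matrix $2\ms m_{F_I^s}(\mu^s_a,\la_j)$, completed by a row of ones if $\eps=-1$
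and by a column of ones if $\eps=1$. It is holomorphic in $s$. Set
\[
\mc N_I=\det\big[2\pi\xi_I'(\mu_a)\de_{ab}-K(\mu_a-\mu_b)\big],\qquad
Q[\sigma]=-\frac12\iint\log\Big(1+\frac{(y-y')^2}{c^2}\Big)\dd\sigma(y)\dd\sigma(y').
\]
We use the known formulae for norms \cite{Ko}, scalar products \cite{Sl} and field form factors
\cite{KKS}. In the present notation they read
\begin{equation}\label{Slav}
W_I=\frac{\ex{Q[\sigma_I]}}{\mc N_I\mc N_{I_0}}\times
\begin{cases}\mc S_I(0)^2,&\eps=\pm1,\\ (P_I/2\pi)^2\,\mc S_I'(0)^2,&\eps=0.\end{cases}
\end{equation}
Let us recall the origin of the second line. For $\eps=0$ and $s$ real, Slavnov's formula states that
$\ex Q\mc S_I(s)^2/\mc N_I\mc N_{I_0}$, with $Q$ evaluated on the boosted roots, equals
$|\langle I|\ex{-2\pi is\sum x_j/L}|I_0\rangle|^2$. Thus $\mc S_I(0)=0$ for $I\neq I_0$. If $P_I\neq0$,
the $s$-derivative of this overlap at $0$ has modulus $2\pi W_I^{1/2}/|P_I|$.

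Given functions $F$, $S$, $\beta$ of the coordinate $z$, define $y_j$ by $y_j+hF(y_j)=z_j$. Put
$F_j=F(y_j)$ and
\begin{equation}
\ms C_{aj}=\frac{h\sin\pi F_j}{\pi(z_a-y_j)}=(-1)^{a-j}\sinc(a-j+F_j).
\end{equation}
The \emph{amplitude} of $I$ is the determinant of the matrix $\ms C_{aj}+hS(z_a,y_j)$, with $a\in I$
and $j\in I_0$. It is completed by the row $h^{1/2}\beta(y_j)$ if $\eps=-1$, and by the column
$h^{1/2}\beta(z_a)$ if $\eps=1$. We denote it by $A_s(I)$ for the choice
\begin{equation}\label{data}
F=F[\ka_I]+sZ,\quad \beta=(2\pi z')^{-1/2},\quad
S=\frac{\ms m_F(\nu,\la)}{\pi\sqrt{z'(\nu)z'(\la)}}-\frac{\sin\pi F(\la)}{\pi(z(\nu)-z(\la))}.
\end{equation}
The kernel $S$ has no pole on the diagonal. We denote the amplitude by $A_s^{\rm ex}(I)$ when, in
\eqref{data}, $F$ is replaced by $F_I^s$ and the coordinate $z$ by $h(\xi_I^s-\frac12)$. For $|s|\le1$
and $T\le N^{1/C}$, the two triples $(F,S,\beta)$ differ by $O(T^Ch)$ within distance $1/CT$ of the
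real axis.

By construction, $A_s^{\rm ex}(I)$ is obtained from $\mc S_I(s)$ by dividing each row and each column
by the square root of $2\pi(\xi_I^s)'$ at the corresponding root. Furthermore,
\[
\mc N_I=\mathfrak d\,(1+O(Th))\prod_a2\pi\xi'_I(\mu_a),\qquad
\prod_j\frac{\xi_I'(\la_j)}{\xi'(\la_j)}=\ex{F_I(-q)-F_I(q)}(1+O(T^2h)),
\]
where $\mathfrak d=\det(1-K/2\pi)>0$ on $L^2(-q,q)$. Consequently
\begin{equation}\label{normal}
W_I=\Phi(\ka_I)\;\mc D\big[A_s^{\rm ex}(I)^2\big]\,(1+O(T^3h)),\qquad
\Phi(\ka)=\mathfrak d^{-2}\ex{Q[\sigma[\ka]]+F[\ka](-q)-F[\ka](q)} .
\end{equation}
For the fields, $\mc D$ is evaluation at $s=0$. For the density, $\mc D=\partial_s^2|_{s=0}$ and $\Phi$
carries the additional factor $(\int p\,\dd\ka)^2/8\pi^2$.

\section{Dependence on the volume}\label{s:frozen}

\subsection{Sums with a frozen shift function}

Cauchy's formula and the reflection formula for $\Gamma$ give
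\begin{equation}\label{vac}
V:=\det[\ms C_{aj}]_{a,j\in I_0}=\prod_{i<j}(1-w_{ij})\ex{w_{ij}}\prod_j\gamma_j(-F_j)\,\gamma_{N+1-j}(F_j),
\end{equation}
where $w_{ij}=(F_i-F_j)/(i-j)$ and $\gamma_j(w)=\prod_{k\ge j}(1+w/k)\ex{-w/k}$. The exponentials in
this formula cancel one another, since $\sum_{i<j}w_{ij}=\sum_jF_j\sum_{i\neq j}(j-i)^{-1}$. As
$|(1+w)\ex{-w}|\le\ex{|w|^2/2}$, we get
\begin{equation}\label{vacb}
|V|\le\exp\big(C\max|F_j|^2\log N+CN^2\max|w_{ij}|^2\big).
\end{equation}

Fix an interval $\mc W$ whose interior contains $[0,1]$ and the saddle-points. Let
$2\le B\le(\log N)^{1/C}$. A \emph{datum} consists of functions $F,S,\beta,\psi_1,\dots,\psi_k$ and
numbers $\psi_1^0,\dots,\psi^0_k$, with $k\le B$, such that:
\begin{itemize}
\item the numbers are bounded by $B$;
\item the functions are holomorphic and bounded by $B$ within distance $1/B$ of $[0,1]$ (for $F$ and
$\psi_i$), of $\mc W\times[0,1]$ (for $S$) and of $\mc W$ (for $\beta$);
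\item $|F(z)-\overline{F(\bar z)}|\le(\log N)^{-3/2}$ on that domain.
\end{itemize}
Given a set $J$ of sites $a$ with $z_a\in\mc W$, let $A(J)$ be the determinant formed by the rows
$a\in J$, defined as above, and by $k$ extra rows $h^{1/2}\psi_i(y_j)$. If $\eps=1$, the extra rows
have last entry $\psi_i^0$.

A particle with $z_a\notin\mc W$ is called \emph{far}. Its row is $h^{1/2}$ times an extra row. The
border row for $\eps=-1$ is an extra row too. Put $r=(\log N)^{-2}$. If $T\le Y$, $|s|\le1$ and
$|\Im s|\le r$, then $A_s(I)$ and $A_s^{\rm ex}(I)$ come from data with $B=(CY)^C$.

\begin{lemma}\label{l:maj}
Let $\bar A(J)$ be the supremum of $|A(J)|$ over all data, and let $n(J)$ be the number of particles
in $J$. Then
\[
\sum_J\bar A(J)^2\le\exp\big((B+\log\log N)^C\big),\qquad
\sum_J2^{n(J)}\bar A(J)^2\le\exp\big((\log N)^2\big).
\]
\end{lemma}

\Proof We first treat a single datum. Let $\ms M$ be the matrix of all rows with $z_a\in\mc W$ and all
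extra rows. By Cauchy--Binet, $\sum|A(J)|^2\le\det\ms M^*\ms M$. Appending the rows $(\ms C_{aj})_j$
with $z_a\notin\mc W$ only increases this determinant. Put $\zeta_j=2i\Im F_j$. Since
$\sum_{a\in\mathbb Z}\sinc(a-u)\sinc(a-u')=\sinc(u-u')$,
\begin{equation}\label{gram}
\sum_{a\in\mathbb Z}\overline{\ms C_{ai}}\,\ms C_{aj}
=\frac{\sin\pi(F_j-\bar F_i)}{\pi(i-j+F_j-\bar F_i)}
=\ms B_{ij}+h\,\mathsf k(z_i,z_j)+O\Big(\frac{B^Ch}{1+|i-j|}\Big).
\end{equation}
Here $\ms B_{ij}=(-1)^{i-j}\sinc(i-j+\zeta_j)$. The function $\mathsf k$ is obtained by dividing
$\sin\pi(F_j-\bar F_i)-\sin\pi\zeta_j$ by $\pi(z_i-z_j)$. It is holomorphic and bounded by $B^C$ within
distance $1/CB$ of $[0,1]^2$.

By polynomial approximation, the matrices $h\mathsf k$ and $hS$ have trace norm at most $B^C$. The
remainder in \eqref{gram} has Hilbert--Schmidt norm at most $B^Ch^{1/2}$, hence trace norm at most
$B^C$. The extra rows and the last column have norm at most $B^C$. Thus $\ms M^*\ms M$ differs from
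$\ms B$ (from $\ms B\oplus1$ if $\eps=1$) by a matrix of trace norm at most $B^C$.

Write $\sinc(i-j+\zeta_j)=\int_{-1/2}^{1/2}\ex{2\pi\sqrt{-1}(i-j+\zeta_j)y}\dd y$ and expand in
$\zeta_j$. This shows that $\|\ms B-1\|\le1/2$. Also $|\det\ms B|\le C$, by \eqref{vacb} applied to
$\zeta$. Therefore $\det\ms M^*\ms M\le\ex{B^C}$. Giving the weight $2$ to each particle adds to
$\ms M^*\ms M$ a positive matrix of trace at most $B^C\log N$. The weighted sum is thus at most
$\exp(B^C\log N)$.

We now take the supremum. Expand the functions of a datum in Chebyshev polynomials. The coefficients
of total degree $l$ are $O(B^C\ex{-2\alpha l})$, with $\alpha=1/CB$. Let each of them vary in a disc of
radius $r^2\ex{-\alpha l}$. This produces data for which $B$ is replaced by a power of $B$ and the
bound $(\log N)^{-3/2}$ is doubled. The first part of the proof applies to them.

At a point of such a polydisc with relative coordinates $t_l$, the value of $|A(J)|^2$ is at most
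$\prod\frac{1+|t_l|}{1-|t_l|}$ times its mean on the distinguished boundary. Only $(B+\log\log N)^C$
coefficients have a degree for which $B^C\ex{-\alpha l/2}>r^2/2$. We choose the centres of their discs
from a grid, so that $|t_l|\le1/2$. The other discs are centred at $0$, and for them
$|t_l|\le\ex{-\alpha l/2}/2$. Both the number of polydiscs and the product above are at most
$\exp((B+\log\log N)^C)$. Summing over $J$ inside the means proves the lemma. \qed

Data form a convex set. By Cauchy's estimate, changing a datum by $\de$ changes $A(J)$ by at most
$\de(\log N)^C\bar A(J)$, where $\bar A$ refers to a slightly larger class.

\begin{lemma}\label{l:size}
Fix a real datum and a smooth function $w$ on $\mc W$ with $|w|=1$. Put
\[
\mc Y_N=\sum_JA(J)^2\prod_{a\in J}w(z_a)\prod_{j\in I_0}w(z_j)^{-1}.
\]
Then $|\mc Y_N-\mc Y_{N'}|\le\ex{B^C}\|w\|^C_{C^5}N^{-1/4}$ for $N\le N'\le4N$.
\end{lemma}

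\Proof Since $|\mc Y_N|\le\ex{B^C}$, we may assume that any given power of $B\|w\|_{C^5}$ is at most
$N^{1/4}$. Below, the $O$'s contain such powers. Let $\ms w$ be the diagonal matrix that equals $w(z_a)$
on the ordinary rows and $\varrho$ on the extra rows. By Cauchy--Binet, $\mc Y_N$ is the coefficient of
$\varrho^k$ in $\det(\ms M^t\ms w\ms M)/\prod w(z_j)$. It is therefore enough to treat $|\varrho|=1$.

Extend $w$, $S$ and $\beta$ by zero outside $\mc W$. With symmetric summation over $a\in\mathbb Z$,
\begin{align*}
\sum_af(z_a)\ms C_{aj}&=f(y_j)\cos\pi F_j+\frac{\sin\pi F_j}\pi\,h\sum_af[z_a,y_j],\\
\sum_aw(z_a)\ms C_{ai}\ms C_{aj}&=w(y_i)\Big(\de_{ij}\big(1+hF'(y_j)\big)
+h\frac{\sin\pi(F_j-F_i)}{\pi(y_i-y_j)}\Big)+h\frac{\sin\pi F_i}\pi\sum_aw[z_a,y_i]\ms C_{aj}.
\end{align*}
Replacing the Riemann sums by integrals, we find
\[
(\ms M^t\ms w\ms M)_{ij}=w(z_j)\big(1+hb(z_j)\big)\de_{ij}+hU(z_i,z_j)+O(h^2),\qquad b=F'-Fw'/w,
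\]
with a $C^1$ kernel $U$ that does not depend on $N$. If $\eps=1$, the last row and column are of the
form $h^{1/2}U_*(z_j)+O(h^{3/2})$, and the corner entry is $U_{**}+O(h)$.

Factor out the diagonal. The product $\prod(1+hb(z_j))$ equals $\exp(\int b)(1+O(h))$, and
$|\exp\int b|\le\ex{2B}$. Identify vectors with step functions on $[0,1]$. The remaining operators
$1+\ms U_N$ and $1+\ms U_{N'}$ differ by an operator of rank $O(N)$ and Hilbert--Schmidt norm $O(h)$. Its
trace norm is thus $O(h^{1/2})$.

For a real datum $\ms B=1$. By the previous proof, all exterior powers of $\ms M$ then have norm at most
$\ex{B^C}$. The same holds for $1+\ms U_N$. Hence the two determinants differ by at most $\ex{B^C}$ times
that trace norm. \qed

\subsection{Reduction to a finite volume}

For $X$ large, put $\LL=\log X$ and $Y=\LL^{50}$. Introduce the cut-off
\[
\chi_X(\ka)=\chi\Big(\frac{\int g_1\dd\ka}{Y}\Big)\chi\Big(\frac{\int g_2\dd\ka}{Y}\Big)
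\prod_{\rm far}\chi\Big(\frac{z_a}X\Big).
\]
By \eqref{Tg}, $T\le CY$ on its support. Let $G_{N,X}$ be the sum \eqref{GN} with $\chi_X(\ka_I)$
inserted. With $u=x(p-p_F)-te$, we compare it with
\begin{equation}
\mc G_{N,X}(s)=\sum_I\chi_X(\ka_I)\,\Phi(\ka_I)\,A_s(I)^2\,\ex{i\int u\,\dd\ka_I}.
\end{equation}

\begin{prop}\label{p:vol}
The limit $G_X=\lim_NG_{N,X}$ exists. There is a constant $C_0\geq10$ with the following property. If
$\log N\ge\log^{C_0}(X+|x|+|t|)$, then
\[
|G_X(x,t)-\mc D\mc G_{N,X}|\le\exp\big(-(\log N)^{1/5}\big).
\]
For $|s|\le r$, the moduli of the terms of $\mc G_{N,X}(s)$ sum to at most $N$. Those with
$n(I)>n_0:=(\log N)^3$ sum to at most $1/N$.
\end{prop}

\Proof There are at most $CY$ far particles. Each carries a factor $h$ and ranges over $O(XN)$ sites.
Also $|\Phi|\le\exp(CY^2\LL)$. Take $C_0$ so large that these factors, and the first bound of lemma
\ref{l:maj}, are all at most $\exp((\log N)^{1/10})$. The last two claims then follow from that lemma.
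Together with \eqref{FPE} and \eqref{normal}, it also gives $G_{N,X}=\mc D\mc G_{N,X}+O(N^{-1/2})$.

We next compare $N$ with $N'\in[N,4N]$, for $s\in[-r,r]$. Fix the far particles, and let $\ka^0$ be the
restriction of $\ka_I$ to $\mc W$. The datum, $\Phi$, $\chi_X$ and the phase depend on $\ka^0$ only
through integrals of functions holomorphic in a fixed neighbourhood of $\mc W$.

Let $\vartheta\in\R^{l_0+1}$ collect the integrals against $\ka^0$ of the Chebyshev polynomials of
$\mc W$ of degree at most $l_0=\lfloor(\log N)^{1/3}\rfloor$. Insert a smooth product partition of unity
in $\vartheta$, with cells of size $\ex{-l_0}$. Keep the cells that meet a configuration, for $N$ or
$N'$, with $\|\ka^0\|\le CY$. There are at most $\ex{Cl_0^2}$ of them. The first three moments control
$\|\ka^0\|$, as in \eqref{Tg}. So every configuration in such a cell has $\|\ka^0\|\le C'Y$.

In each cell, replace $\ka^0$ by one fixed representative in the datum, in $\Phi$, in $\chi_X$ and in the
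phase. These quantities change by at most $\ex{-l_0/C}$. By lemma \ref{l:maj}, so does the whole sum,
with a larger $C$.

Now write the cut-off function of each cell as a Fourier integral. A Fourier mode in $\vartheta$ is a
weight of the type treated in lemma \ref{l:size}. The integral of $\|w\|_{C^5}^C$ against the modulus of
the Fourier transform is at most $\ex{Cl_0^2}=N^{o(1)}$. Finally, the sums over far particles are Riemann
sums of functions with Lipschitz constant $N^{o(1)}$. Altogether,
\[
|\mc G_{N,X}(s)-\mc G_{N',X}(s)|\le\ex{-l_0/C}.
\]
On the disc $|s|\le r$ both sums are holomorphic and at most $\exp(C(\log N)^{1/10})$. A finite
difference in $s$ therefore gives the same estimate for $\mc D\mc G$, with a larger $C$. Summing it along
the sequence $4^jN$ proves the proposition. \qed

\section{Factorization at a complex boost}\label{s:fact}

In this section $T\le(\log N)^{1/C}$, $|s|\le1$ and $|\Im s|\ge y_0:=(\log N)^{-10}$. Since $Z\ge1$, one
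has $|\sin\pi F|\ge|\Im s|$ within distance $2d$ of $[0,1]$, where $d=|\Im s|/CT$. What follows applies to
$A_s^{\rm ex}$ as well as to $A_s$. Define
\[
R_0(\om)=\prod_j\frac{\om-z_j}{\om-y_j},\qquad
R(\om)=\frac{R_0(\om)}{(\om-i)^{\eps}}\prod_a(\om-z_a)^{\varsigma_a},\qquad
\Omega(\om)=\prod_j\big(1+hF[\om,y_j]\big),
\]
where $a$ runs over the excitations. With $F=F(z_a)$, put
\begin{equation}\label{alpha}
\alpha(a)=\begin{cases}
\Omega(z_a)\,\dfrac{\Gamma(a)}{\Gamma(a+F)}\,\dfrac{\Gamma(a-N+F)}{\Gamma(a-N)},&a>N,\\[3mm]
\dfrac{\sin\pi F}{\pi\,\Omega(z_a)}\,\dfrac{\Gamma(a+F)}{\Gamma(a)}\,
\dfrac{\Gamma(N+1-a-F)}{\Gamma(N+1-a)},&1\le a\le N.\end{cases}
\end{equation}
For $a\le0$, use the first line with $(a,F)$ replaced by $(N+1-a,-F)$ in the Gamma functions.

We treat the border as a row (if $\eps=-1$) or a column (if $\eps=1$) attached to the fictitious node $i$.
Its Cauchy part is $h\sin\pi F_j/\pi(i-y_j)$, respectively $h/(z_a-i)$. We extend $S$ near $i$, as a
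constant in the relevant variable, so that this row or column equals $h^{1/2}$ times the true border.

Let $\gamma$ bound the $d$-neighbourhood of $[0,1]$. Let $\gamma'$ bound the $2d$-neighbourhood of $[0,1]$
and of the particles. Add a small circle around $i$ to $\gamma$ if $\eps=1$, and to $\gamma'$ if $\eps=-1$.
On $L^2(\gamma)$, with integration $\dd y'/2\pi i$, consider the kernel
\begin{equation}
\mc U(y,y')=\frac{\pi R(y)}{\sin\pi F(y)}\oint_{\gamma'}\frac{S(\om,y')}{R(\om)(y-\om)}\frac{\dd\om}{2\pi i}.
\end{equation}
On the circle around $i$, the factor $\pi/\sin\pi F$ is replaced by $1$.

\begin{prop}
With products running over the excitations,
\begin{equation}\label{fact}
A_s(I)=\pm\,V\,R_0(i)^{-\eps}\,h^{n/2}\prod_a\frac{\alpha(a)}{(z_a-i)^{\eps\varsigma_a}}
\prod_{a<b}(z_a-z_b)^{\varsigma_a\varsigma_b}\;\det(1+\mc U).
\end{equation}
\end{prop}

\Proof We have $A_s=h^{-|\eps|/2}\det(\ms C+hS)$, where now $\ms C_{aj}=c_j/(x_a-y_j)$ is a square Cauchy
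matrix. Its nodes $x_a$ and $y_j$ are the zeroes and poles of $R$.

Compare $\det\ms C$ with $V$ by Cauchy's formula. A particle contributes $R_0(z_a)$ and a hole contributes
$1/R_0'(z_a)$. The fictitious node contributes $R_0(i)$ or $h/R_0(i)$. There is also one factor for each
pair of these points. The identity $(\om-y_j)(1+hF[\om,y_j])=\om+hF(\om)-z_j$ shows that
$R_0(z_a)=\alpha(a)$ for a particle and $1/R_0'(z_a)=\pm h\alpha(a)$ for a hole. This accounts for all
factors but the last.

Next, $(\ms C^{-1})_{ja}=\operatorname{Res}_{y_j}R\cdot\operatorname{Res}_{x_a}R^{-1}/\big(c_j(y_j-x_a)\big)$.
In $\det(1+\ms C^{-1}hS)$, the sum over $a$ is the integral over $\gamma'$. The sums over $j$ in the
expansion of this determinant are the residues of the integrals over $\gamma$. \qed

We record three estimates. First, with relative errors $O(N^{-1/3})$,
\begin{equation}\label{lims}
\Omega(\om)\simeq\exp\int_0^1F[\om,z]\dd z,\qquad
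R_0(\om)\simeq\exp\int_0^1\frac{F(z)\dd z}{z-\om}\quad(\om\in\gamma\cup\gamma'\cup\{i\}).
\end{equation}
Second, $\log\gamma_j(w)=-w^2/2j+O(|w|^2(1+|w|)/j^2)$ for $j\ge2|w|$, and $|\gamma_j(w)|\le\ex{|w|^2/j}$ for
all $j$. Insert this in \eqref{vac}, freezing $F_j$ at $F(0)$ or $F(1)$ for the $N^{1/4}$ factors nearest to
each end. One obtains
\begin{equation}\label{Vas}
V=h^{(F(0)^2+F(1)^2)/2}\,\mathfrak c[F]\,(1+O(N^{-1/3})),\qquad|\mathfrak c[F]|\le\ex{CT^2\log2T},
\end{equation}
where $\mathfrak c$ is holomorphic in $F$ and independent of $N$.

Third, $\mc U(y,y')$ is holomorphic in $y'$ on a fixed neighbourhood of $[0,1]$. Suppose that it is bounded
there by $\mathfrak M\ge2$. Polynomial approximation bounds its $l$-th singular value by
$C\mathfrak M\ex{-l/C}$. Hence
\begin{equation}\label{Fb}
\log|\det(1+\mc U)|\le C\log^2\mathfrak M .
\end{equation}
By Cauchy's estimate, changing the kernel by $\de\mathfrak M$ changes the determinant by at most
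$\de\exp(C\log^2\mathfrak M)$. If all $|z_a|\le2X$, one may take $\mathfrak M=(X/d)^{C(n+T)}$.

\section{Localization}\label{s:loc}

From now on $N_0=\lfloor\exp(\LL^{C_0+1})\rfloor$ and $N_0\le N\le4N_0$. The numbers $r$, $y_0$, $n_0$ are
computed with $N_0$. A quantity is \emph{polylog} if it is bounded by a power of $\LL$, and \emph{negligible}
if it is $O(X^{-M})$ for all $M$. Let $\mc C=\{|s|=r,\ |\Im s|\ge y_0\}$. By lemma \ref{l:sub}, an estimate
proved on $\mc C$ extends to $|s|\le r/2$. It then survives the application of $\mc D$, up to a polylog factor.

\subsection{Large rapidities}

\begin{prop}\label{p:uv}
Let $\mc K$ be a compact subset of $\{t\neq0\}$ or of $\{t=0,\,x\ne0\}$. Then $G_{2X}-G_X$ is negligible,
uniformly on $\tau\mc K$ for $1\le\tau\le4X$.
\end{prop}

\Proof Since $|P_I|\le X^C$, the change of $Y$ is negligible by proposition \ref{p:tail}. There remains the
change of the last factor of $\chi_X$. It vanishes unless some particle has $|z_a|\ge X$. By proposition
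\ref{p:vol}, whose proof applies to this cut-off as well, it is enough to estimate the corresponding part of
$\mc G_{N,X}(s)$ for $|s|\le r$.

For each far particle, insert a Gevrey partition of unity into intervals of length $X^{1/2}$. Fix the intervals.
Group them into clusters, joining two intervals when their distance is at most $10X^{1/2}$. There are at most
$CY$ intervals, so one cluster lies in $|z|\ge X/2$.

Translate the particles of this cluster by a common amount $b$. The functions $\theta$ and $\log(1+\la^2/c^2)$
are holomorphic off the imaginary axis, and differences of rapidities inside the cluster are multiplied by
$1+O(X^{-2})$. Hence $\Phi$ and the datum are holomorphic in $|b|\le2X^{1/2}$. There $F$ changes by
$O(YX^{-1/2})$, both on $\mc W$ and at the particles. The datum thus stays in a class with $B=Y^C$.

The cut-offs are Gevrey in $b$ at scale $X^{1/2}/Y^C$. On the cluster, the real parts of
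$u'=2p_F(x-tv)$ all have the same sign and modulus at least $1/C$. Lemma \ref{l:nsp}, applied to the sum over
$b\in h\mathbb Z$, gains a factor $\exp(-X^{1/5})$. By lemma \ref{l:maj}, the remaining sums cost
$\exp(\text{polylog})$. \qed

\subsection{Proof of theorem \ref{t:lim}}

Let $\ms W_N=\sum W_I\de_{(P_I,E_I)}$, and let $\ms W_{N,X}$ be the same measure with $\chi_X$ inserted. For fixed
$X$ the latter have supports in a fixed compact set, and their Fourier transforms converge. So they converge
weakly. By proposition \ref{p:tail}, $\chi_X=1$ on any given bounded set of $(P,E)$ once $X$ is large. Hence
$\ms W_N$ converges vaguely to a measure $\ms W$.

The double commutators of $H$ with the Fourier modes of the density and of the field give, for
$k\in2\pi\mathbb Z/L$,
\[
\sum_{P_I=k}E_IW_I=\frac{Dk^2}L\quad(\eps=0),\qquad
\sum_{\eps=\pm1}\;\sum_{P_I=\eps k}(E_I+\eps h_0)W_I=\frac{k^2+4cD}L .
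\]
For the fields, the mass of $\{|P|\le k\}$ is at most $Ck$ when $k\ge1$, by the canonical commutation relations.
For the density, the mass of $\{|P|\le k,\ E\le1\}$ is at most $Ck^2$. Indeed, states with $T\le C$ and $E\le1$ lie
in a fixed compact set, and proposition \ref{p:tail} bounds the others. As $E_I\ge-C$, in all cases
\[
\int_{|P|\le k}(1+|E|)\,\dd\ms W_N\le Ck^3\qquad(k\geq1).
\]
So $\ms W_N$ and its $P$-marginal converge as tempered distributions. By dominated convergence, $G_X\to G$ and
$G_X(\cdot,0)\to G(\cdot,0)$ in the same sense. By proposition \ref{p:uv}, the convergence along $2^jX$ is
locally uniform on the two sets in the statement. \qed

\subsection{Reduction to the sectors}

Fix an admissible ray and let $\tau\in[X,4X]$. Propositions \ref{p:vol} and \ref{p:uv} show that
\begin{equation}\label{red}
G(x,t)=\mc D\mc G_{N,X}+\text{negligible}.
\end{equation}
Let $\Xi=\LL^{C_1}$, with $C_1$ to be chosen large. Fix small disjoint neighbourhoods of $0$, $1$ and the
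saddle-points. We say that $I$ has type $\bm$ if $n(I)\le n_0$, all its excitations lie in these neighbourhoods,
and their net charges are $\ell_-$, $\ell_+$ and $n_i$ respectively. Let $D_-$ (resp. $D_+$) be the sum of the
distances to $0$ (resp. $1$) of the excitations near that point. For $I$ of type $\bm$ put
\[
\Theta_\bm(I)=\chi\Big(\frac{\tau D_+}{n_0\Xi}\Big)\chi\Big(\frac{\tau D_-}{n_0\Xi}\Big)
\prod_i\prod_{z_a\text{ near }\om_i}\chi\Big(\frac{\tau^{1/2}(z_a-z(\om_i))}{\Xi}\Big),
\]
and put $\Theta_\bm(I)=0$ otherwise. Let $\Sigma_\bm(s)$ be the sum $\mc G_{N,X}(s)$ with $\Theta_\bm$ inserted.

\begin{prop}\label{p:loc}
$\mc G_{N,X}(s)-\sum_\bm\Sigma_\bm(s)$ is negligible for $|s|\le r/2$.
\end{prop}

\Proof We may assume that $s\in\mc C$, and discard the terms with $n>n_0$. The square of \eqref{fact} vanishes when
two particles or two holes coincide. We may therefore sum over labelled excitations independently.

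For each excitation, insert a Gevrey partition of unity with two kinds of pieces. The \emph{central} pieces are
supported within $\Xi/\tau$ of $0$ or $1$, or within $\Xi/\tau^{1/2}$ of a saddle-point. Each other piece is supported
on an interval of length $w$, at distance at least $2w$ from these points. We take $w=\Xi/C\tau$ in the neighbourhoods
of $0$ and $1$, and $w=\Xi/C\tau^{1/2}$ elsewhere.

If all pieces are central, then $\sum\Theta_\bm=1$ and nothing is left. Otherwise, choose an excitation in a
non-central piece and move it in the complex $w$-neighbourhood of its interval. This changes $F$ by $O(w)\ll y_0$, and
the contours $\gamma$, $\gamma'$ can be kept fixed. By \eqref{alpha}--\eqref{Fb}, $\Phi A_s^2$ is holomorphic in this
variable and bounded by $\exp(\text{polylog})$. The power of $\LL$ in this bound does not depend on $C_1$.

All cut-offs are Gevrey at scale $w$. The saddle-points are non-degenerate and differ from $\pm q$, so
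$|u'|w\ge\Xi/C$ on that neighbourhood. Lemma \ref{l:nsp} gains $\exp(-\Xi^{1/2}/C)$. The other sums have at most
$(XN)^{Cn_0}=\exp(\text{polylog})$ terms. It remains to take $C_1$ large. \qed

\section{The asymptotic expansion}\label{s:exp}

Write $m=1+|\ell_+|+|\ell_-|+\sum|n_i|$. In this section $f_\pm(s)=f_\pm\pm s\mc Z$. The quantities $\Delta_\bm(s)$ and
$\mc T_\bm(s)$ are defined with $f_\pm(s)$ in place of $f_\pm$. In the sector $\bm=0$ of the density, we keep the factor
$P_I^2/8\pi^2$ outside $\Phi$ and return to it at the end.

\subsection{The amplitudes}

\begin{lemma}\label{l:amp}
The functions $a_N(s)=h^{-f_+(s)^2-f_-(s)^2-\sum n_i^2}\,\Phi(\ka_{I_\bm})A_s^{\rm ex}(I_\bm)^2$ converge locally
uniformly on $|s|<1$ to a holomorphic function $a_\bm(s)$.
\end{lemma}

\Proof Let $|\Im s|\geq y_0$. We count the powers of $h$ in the square of \eqref{fact}. Near $1$, the excitations give
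$h^{\ell_+^2+2\ell_+F(1)}$ and $V^2$ gives $h^{F(1)^2}$. The total is $h^{f_+(s)^2}$. The same holds near $0$ with
$f_-(s)$. A saddle-point gives $h^{n_i^2}$.

By \eqref{lims}, \eqref{Vas} and Stirling's formula, all other factors converge for fixed non-real $s$. By \eqref{Fb},
$\log|a_N(s)|\le C\log^2(2/|\Im s|)$. For $|\Im s|\le y_0$, lemma \ref{l:maj} gives $|a_N|\le N^C$. The integral of
$\log^+|a_N|$ over the unit circle is therefore bounded. Hence $a_N$ is locally bounded in the disc, and Vitali's theorem
applies. \qed

For the density and $\bm\ne0$, $a_N$ has a double zero at $s=0$, because $\mc S_{I_\bm}(0)=0$. Thus \eqref{normal} shows,
in all cases, that the limit \eqref{Am} exists. Apart from the sector $\bm=0$ of the density, where it vanishes,
\begin{equation}\label{Aa}
\mc A_\bm=(2p_F)^{-f_+^2-f_-^2-\sum n_i^2}\,\mc Da_\bm .
\end{equation}
In that sector $a_0(0)=1$, since the ground state is normalized.

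\subsection{Form factors in a sector}

The excitations near $1$ and $0$ are encoded by Young diagrams $\Lambda_+$ and $\Lambda_-$, relative to the shifted Fermi
sea of $I_\bm$. Then $D_\pm=h(|\Lambda_\pm|+\ell_\pm^2/2)$. Let
$\ms s_\Lambda(f)=\prod_{\square\in\Lambda}(f+\mathrm{content})/\mathrm{hook}$. We use the identity \cite{KOV}
\begin{equation}\label{KOV}
\sum_{|\Lambda|=k}\ms s_\Lambda(f)\,\ms s_\Lambda(f')=\frac{(ff')_k}{k!}.
\end{equation}

Set $\varpi=X/N_0$ and choose $N=\lfloor\tau/\varpi\rfloor$. Put $\de=\tau^{-1/2}$, so that $h=\varpi\de^2(1+O(h))$. Up to
this error, we can write the positions of the excitations as
\begin{equation}\label{pos}
1\pm\de^2\varpi(j-\tfrac12),\qquad\mp\de^2\varpi(j-\tfrac12),\qquad z(\om_i)+\de\,\eta_a ,
\end{equation}
with integers $j\ge1$ and real $\eta_a$. On the support of $\Theta_\bm$, the numbers $\varpi j$ and $\eta_a$ are polylog.

\begin{lemma}\label{l:sec}
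For $s\in\mc C$ and $I$ in the support of $\chi_X\Theta_\bm$,
\begin{equation}\label{sec}
\Phi A_s(I)^2\,\ex{i\int u\,\dd\ka_I}=\ex{ixP_\bm-itE_\bm}\,\mc H\,
\prod_\pm h^{f_\pm(s)^2}\ms s_{\Lambda_\pm}(f_\pm(s))^2\;\prod_ih^{|n_i|}\!\!\prod_{a<b\text{ near }\om_i}\!\!(z_a-z_b)^2 .
\end{equation}
The factor $\mc H$ has the following properties.
\begin{itemize}
\item[(i)] $|\mc H|\le\exp(Cm^2(\log\LL)^2)$, with $C$ independent of $\bm$.
\item[(ii)] For fixed $\bm$, $\mc H=h^{\rho(\de)}\widehat{\mc H}(\de)+O(N^{-1/4})$. The functions $\rho$ and
$\widehat{\mc H}$ depend on $s,\varpi,\Lambda_\pm,\eta$, and on $\tau$ only through $\de$. They are holomorphic in
$|\de|\le\de_0$, where $1/\de_0$ is polylog. There $|\rho|\le1/\log N$ and $|\widehat{\mc H}|\le X^{o(1)}$. They are
invariant under $(\de,\eta)\mapsto(-\de,-\eta)$.
\item[(iii)] One has $\rho(0)=0$. With $u_0=u/\tau$, viewed as a function of $z$,
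\[
\widehat{\mc H}(0)=\frac{a_\bm(s)}{\prod_i\prod_{j<|n_i|}j!^2}\exp i\Big(\varpi u_0'(1)\big(|\Lambda_+|+\tfrac{\ell_+^2}2\big)
-\varpi u_0'(0)\big(|\Lambda_-|+\tfrac{\ell_-^2}2\big)+\sum_{i,a}\tfrac12\varsigma_au_0''(z(\om_i))\eta_a^2\Big).
\]
\end{itemize}
\end{lemma}

\Proof Consider the excitations near $1$. In \eqref{fact} they produce a Cauchy product in the integers $j$. They also produce
the factors $\Gamma(j+F)/\Gamma(j)$ for a particle and $\pi^{-1}\sin(\pi F)\,\Gamma(j-F)/\Gamma(j)$ for a hole.

Suppose first that $F$ is constant in these factors. If $\ell_+=0$, their product is Giambelli's determinant for
$\pm\ms s_{\Lambda_+}(F)$. A shift of the row labels by $\ell_+$ turns $F$ into $F+\ell_+$. So in general the product equals
its value for $I_\bm$ times $\pm\ms s_{\Lambda_+}(F+\ell_+)$. The same holds near $0$, with $-F+\ell_-$.

We take for these constants the values at $1$ and $0$ of $F[\ka_\bm]+sZ$. Let the positions be given by \eqref{pos}, with $\de$
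complex. Then $F(z_a)$ is holomorphic in $\de$ and differs from the constant by $|\de|$ times a polylog. Its imaginary part is at
least $y_0/2$ in modulus, and there are at most $n_0$ excitations. The correction to the above factors is therefore holomorphic
in $\de$ and equal to $\exp(O(|\de|\,\text{polylog}))$.

In every other ratio of Gamma functions the argument is of order $N$, and we use Stirling's formula. We also use \eqref{lims} and
\eqref{Vas}. The total errors are $O(N^{-1/4})$. After this, $h$ appears only as a power whose exponent is holomorphic in $\de$.
Its value at $\de=0$ was computed in lemma \ref{l:amp}. This defines $\rho$.

All remaining factors are holomorphic functions of the positions, and so is the phase $\de^{-2}\int u_0\,\dd(\ka_I-\ka_\bm)$. At
$\de=0$, a particle and a hole at the same boundary cancel in $F$, $R$, $\Phi$ and $\Omega$. We thus recover the limit computed in
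lemma \ref{l:amp}. For $I_\bm$, the squared Vandermonde product at $\om_i$ equals $h^{n_i^2-|n_i|}\prod_{j<|n_i|}j!^2$. This proves
(iii), and (ii) apart from the bound on $\widehat{\mc H}$.

It remains to estimate the factors. Note that $m\le CY$ is polylog. For $|\de|\le\de_0$, the deviations from $\de=0$ cost a bounded
factor outside the Fredholm determinant. The configuration $I_\bm$ involves $O(m)$ Gamma factors, each at most $(m/y_0)^{Cm}$, and
$O(m^2)$ differences, each at most $Cm$ after rescaling. Moreover $|\Phi|\le\ex{Cm^2}$, and $\mathfrak c[F]$ is bounded by
\eqref{Vas}. Finally $|R^{\pm1}|\le(C/d)^{Cm}$ on the contours and $|S|\le\ex{Cm}$. So \eqref{Fb} holds with $\mathfrak M=(C/d)^{Cm}$.
Since $1/d$ is polylog, we obtain (i), and the same bound for $\widehat{\mc H}$. \qed

By \eqref{KOV}, $\sum_{|\Lambda|\le k}|\ms s_\Lambda(f)|^2\le(\mathrm ek)^{|f|^2}$. Here $k\le2n_0\Xi/\tau h$, and $h^{-2(\Im f)^2}$ is
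bounded because $\Im f=O(r)$. Hence, on $\mc C$, the moduli of the terms of $\Sigma_\bm$ sum to at most
\begin{equation}\label{mass}
\exp\big(Cm^2(\log\LL)^2\big)\,X^{-\Re\Delta_\bm(s)} .
\end{equation}
The identity $Z=1+\phi(\cdot,-q)-\phi(\cdot,q)$ gives $f_+=\ell_+\mc Z+O(1+\sum|n_i|)$. Therefore $\Delta_\bm\ge m^2/C-C$. Only finitely
many sectors have $\Delta_\bm\le M$. By \eqref{mass} and lemma \ref{l:sub}, the sectors with $m\ge m_0(M)$ contribute $O(X^{-M})$ to
\eqref{red}.

\subsection{Proof of theorem \ref{t:main}}

\subsubsection*{$\bullet$ Expansion of one sector}

Fix $\bm$, an integer $k_1$ and $s\in\mc C$. On this sector $\chi_X=1$. Insert \eqref{sec} into $\Sigma_\bm$, and replace the sums over
excitations near the saddle-points by integrals over $\eta$. The error is negligible, and the powers of $\de$ combine into
$\tau^{-\sum n_i^2/2}$. In the variables $\Lambda_\pm$ and $\eta$, the cut-offs do not depend on $\tau$, up to $O(h)$.

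Expand $h^{\rho(\de)}\widehat{\mc H}(\de)$ in $\de$ to order $2k_1$, keeping $\log h$ fixed. The coefficient of $\de^l$ is a polynomial of
degree at most $l$ in $\log h=\log\varpi-\log\tau+O(h)$. Odd orders vanish upon integration over $\eta$. The remainder is bounded by
Cauchy's estimate and \eqref{mass}. We obtain
\begin{equation}\label{exps}
\frac{\Sigma_\bm(s)}{\mc T_\bm(s)}=b_0(s)+\sum_{1\le k<k_1}\frac{b_k(s,\log\tau)}{\tau^k}+O(X^{-k_1+1/2}),\qquad\tau\in[X,4X].
\end{equation}
Here $b_k$ is a polynomial of degree at most $2k$ in $\log\tau$. Its coefficients may depend on $X$, but not on $\tau$.

\subsubsection*{$\bullet$ The leading coefficient}

We compute $b_0$ from lemma \ref{l:sec}(iii). First, the condition $n\le n_0$ can be dropped. To see this, apply lemma \ref{l:maj} to the
datum with constant $F=f$ and $S=0$. The amplitude of a diagram $\Lambda$ at the right boundary, with $h|\Lambda|\le1$, is then
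$V\ms s_\Lambda(f)\ex{O(h|\Lambda|)}$, and $|V|\ge N^{-C}$. So diagrams with more than $n_0/5$ diagonal boxes have a negligible total weight.

By \eqref{KOV}, each boundary now gives a sum $\sum_k\frac{(f^2)_k}{k!}\ex{ik\vartheta}$, with $\vartheta=\varpi u_0'(1)$ or
$-\varpi u_0'(0)$. It is cut off smoothly at $k\asymp n_0\Xi/\varpi$. Compare it with its Abel sum $(1-\ex{i\vartheta})^{-f^2}$. The difference
splits into dyadic blocks, and it is negligible by lemma \ref{l:nsp}. Note that
\[
u_0'(1)=2p_F(x_0-v_Ft_0),\qquad u_0'(0)=2p_F(x_0+v_Ft_0),\qquad u_0''(z(\om_i))=-4p_F^2t_0v'(\om_i)/p'(\om_i).
\]
In the same way, the cut-offs in $\eta$ can be removed, which leaves the integrals
\[
\frac1{n!}\int\prod_{a<b}(\eta_a-\eta_b)^2\,\ex{-\mathfrak a\sum\eta_a^2/2}\,\dd^n\eta=(2\pi)^{n/2}\mathfrak a^{-n^2/2}\prod_{j<n}j!\,,
\]
with $n=|n_i|$ and $\mathfrak a=-i\,\mathrm{sgn}(n_i)u_0''$. These factors are exactly those of \eqref{Tm}. Up to a negligible error we may
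thus take
\begin{equation}\label{b0}
b_0(s)=(2p_F)^{-f_+(s)^2-f_-(s)^2-\sum n_i^2}\,a_\bm(s),
\end{equation}
which is holomorphic in the unit disc.

\subsubsection*{$\bullet$ Removing the boost}

Let $\Pi$ be the orthogonal projection in $L^2[X,4X]$ onto the span of the functions $\tau^{-k}\log^j\tau$, with $1\le k<k_1$ and $j\le2k$.
This span is invariant under dilations. So $\Pi$ is bounded in the supremum norm, uniformly in $X$. For each $\tau$, the function
\[
s\mapsto\Big((1-\Pi)\big[\Sigma_\bm(s)/\mc T_\bm(s)-b_0(s)\big]\Big)(\tau)
\]
is holomorphic and at most $N^C$ on $|s|\le r$. On $\mc C$ it is $O(X^{-k_1+1/2})$. By lemma \ref{l:sub}, \eqref{exps} holds on $|s|\le r/2$,
with coefficients holomorphic in $s$.

Multiply by $\mc T_\bm(s)$ and apply $\mc D$. For the density this raises the degrees in $\log\tau$ by at most two. It creates no logarithm in
the leading term, because $a_\bm$ has a double zero. By \eqref{Aa},
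\begin{equation}\label{win}
\mc D\Sigma_\bm=\mc T_\bm\Big\{\mc A_\bm+\sum_{1\le k<k_1}\frac{p^X_{\bm,k}(\log\tau)}{\tau^k}+O(X^{-k_1+1})\Big\},\qquad\tau\in[X,4X].
\end{equation}

There remains the sector $\bm=0$ of the density, with its factor $P_I^2/8\pi^2$. Here $P_I=2p_F\de^2\varpi(|\Lambda_+|-|\Lambda_-|)$, up to a
relative error $O(h)$. The same argument applies, with an extra factor $\tau^{-2}$. The leading term is now
$-(8\pi^2)^{-1}b_0(s)\,\partial_x^2\mc T_0(s)$, where
\[
\mc T_0(s)=\big([-i(x-v_Ft)]\,[i(x+v_Ft)]\big)^{-s^2\mc Z^2}.
\]
Since $b_0(0)=1$, its second derivative at $s=0$ is $-\frac{\mc Z^2}{4\pi^2}\big[(x-v_Ft)^{-2}+(x+v_Ft)^{-2}\big]$. This is the first term of
\eqref{zero}.

\subsubsection*{$\bullet$ Patching the windows}

Combine \eqref{red}, proposition \ref{p:loc} and \eqref{win}. Subtract from $G$ the leading terms of the sectors with $m<m_0(M)$. On each window
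$[X,4X]$, the difference lies within $O(X^{-M})$ of a fixed finite-dimensional space. This space is spanned by the functions
$\mc T_\bm\tau^{-k}\log^j\tau$ with $k\ge1$ and $j\le2k+2$, where $k\geq3$ in the sector $\bm=0$ of the density. By lemma \ref{l:glue}, a single
element of this space approximates the difference up to $O(\tau^{-M+2})$.

The coefficients of distinct functions $\ex{i\om\tau}\tau^{-\alpha}\log^j\tau$ in such an expansion are unique. They therefore agree for different
values of $M$. If one of these functions occurs in several sectors, we attribute it to one of them. This defines the polynomials $p_{\bm,k}$ and
proves the theorem. \qed

\subsection{Proof of corollary \ref{c:dom}}

As $c\to\infty$, one has $q\to\pi D$ and $\phi\to0$, and $v-2\la\to0$ uniformly with its derivative. This gives the claims on the ray and on
$\Delta_\bm$. For non-real $s$, the limit of \eqref{fact} that defines $a_\bm(s)$ is continuous in $1/c$ up to $1/c=0$. The bound
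$\log|a_\bm(s)|\le C\log^2(2/|\Im s|)$ is uniform in this regime. By Vitali's theorem again, $\mc A_\bm$ converges to its value at $c=\infty$. There
\eqref{Slav} describes free fermions, for which $W_I=L^{-2}$ if $I$ has one particle and one hole. So the limit is $1/4\pi^2$. The conformal terms
are $O(\tau^{-2})$, because $\mc Z\ge1$. \qed

\section{Conclusion}

We have obtained the full asymptotic expansion of the ground state two-point functions of the non-linear Schr\"odinger model at finite coupling, in
real time. Each harmonic is a power law multiplied by a series in $1/\tau$ with logarithmic coefficients, and its amplitude is a single rescaled
form factor. The proof uses only finite form factor sums.

Three questions seem natural. The first is the behaviour on the light cone, where a saddle-point meets the Fermi boundary. The second is an explicit
description of the polynomials $p_{\bm,k}$. The third is the extension to the XXZ chain, where the intermediate states involve complex Bethe roots.

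\appendix

\section{Proof of proposition \ref{p:tail}}\label{a:tail}

\subsection{A linear relation valid for all states}

Let $\ka'$ have mass $+1$ at each root $\mu_a\notin[-q,q]$, and mass $-1$ at each point $\xi_I^{-1}(a)\in[-q,q]$ with $a\notin I$. By the definitions of
$f^{\rm dr}$ and $\xi_I$,
\[
\sum_{a\in I}f(\mu_a)=\sum_{a\in I}f^{\rm dr}(\mu_a)-\int_{-q}^qf^{\rm dr}\,\Big(\xi_I'-\frac L{2\pi}\Big)\dd\la .
\]
Replace $\int f^{\rm dr}\xi_I'$ by its Riemann sum and subtract the same formula for $I_0$. Uniformly in $I$,
\begin{equation}\label{lin}
\int f\,\dd\sigma_I=\int f^{\rm dr}\dd\ka'+O\big(\|f^{\rm dr}\|_{C^1[-2q,2q]}\big).
\end{equation}
Let $\ell'_\pm$ be the charges of $\ka'$ on $\R_\pm$. Let $T_1$ be the sum of $\min(1,\mathrm{dist}(\cdot,\{\pm q\}))$ over its atoms. The choice $f=1$ gives
$|\ell_+'+\ell'_-|\le C(1+T_1)$. Together with $T\le C(1+\|\sigma_I\|)$, this yields
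\begin{equation}\label{T1}
T\le C\big(1+T_1+|\ell'_+-\ell'_-|\big).
\end{equation}
The choices $f=\la^2-h_0$ and $f=\la$ give $E_I=\int e\,\dd\ka'+O(1)$ and $P_I=\frac12\int e'\dd\ka'+O(1)$. The function $e$ has the sign of the atoms of
$\ka'$, has simple zeroes at $\pm q$, and tends to infinity. The first assertions of the proposition follow.

\subsection{The monodromy matrix}

We use the following facts on the monodromy matrix $\ms T(z)$ of the model \cite{KBI,Gu}. Its entries are bounded between sectors with fixed numbers of
particles. They satisfy $\ms T_{11}(z)^*=\ms T_{22}(\bar z)$, $\ms T_{12}(z)^*=\ms T_{21}(\bar z)$ and, up to a sign that plays no role,
\begin{equation}\label{RTT}
[\ms T_{ab}(z),\ms T_{a'b'}(w)]=\frac{ic}{z-w}\big(\ms T_{a'b}(z)\ms T_{ab'}(w)-\ms T_{a'b}(w)\ms T_{ab'}(z)\big).
\end{equation}
For $z=i\eta$, the normal ordered series for $\ms T_{11}$ and $\ms T_{22}$ have non-negative kernels. The transfer matrix $\ms t=\ms T_{11}+\ms T_{22}$ acts on
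$|I\rangle$ by
\[
t_I(\eta)=\ex{\eta L/2}\prod\Big(1+\frac c{\eta+i\mu_a}\Big)+\ex{-\eta L/2}\prod\Big(1-\frac c{\eta+i\mu_a}\Big).
\]
We take $\eta$ large and then $N$ large. The second term is then exponentially small compared with $\ex{\eta L/2}$.

Let $\ms T$ stand for $\ms T_{21}$, $\ms T_{22}$ or $\ms T_{12}$, according as $\eps=-1$, $0$ or $1$. Then
\begin{equation}\label{zm}
|\langle I|\ms T(i\eta)|I_0\rangle|^2\ge c^{-|\eps|}\,|t_I(\eta)-t_{I_0}(\eta)|^2\,\widetilde W_I .
\end{equation}
This is the zero mode relation, see \cite{PRS}. For $\eps=-1$, take matrix elements of $[\ms t(z),\ms T_{21}(w)]$ and let $w\to i\infty$. On Bethe vectors,
$\ex{iwL/2}\ms T_{11}(w)\to1$, $\ex{iwL/2}\ms T_{22}(w)\to0$, and $w\ex{iwL/2}\ms T_{21}(w)$ tends to $\sqrt c\,\Psi(0)$ up to a phase. The case $\eps=1$ is the
adjoint one. For $\eps=0$, the boosted state is an eigenvector of the twisted transfer matrix $\ms T_{11}+\ex{\pm2\pi is}\ms T_{22}$. Pair it with the ground state
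and differentiate at $s=0$.

We now bound the entries. Let $\mathfrak t_n$ be the eigenvalue of $\ms t(i\eta)$ on the $n$-particle ground state, at fixed $L$. That state is positive. By the Schur
test, $\ms T_{11}(i\eta)$ and $\ms T_{22}(i\eta)$ have norm at most $\mathfrak t_n$ on the $n$-particle sector.

By \eqref{comp}, the roots of two consecutive ground states differ by $O(1/L)$. Also $\log|1+c/(\eta+iy)|=\log(1+c/\eta)+O(\eta^{-3})$, in $C^1$ on compact sets. Hence
\[
\mathfrak t_{n+1}/\mathfrak t_n=1+c/\eta+O(\eta^{-3})\qquad(n\le2N).
\]
Let $\mathfrak b_n$ be the norm of $\ms T_{12}(\pm i\eta)$ on the $n$-particle sector. Applying \eqref{RTT} to the commutator of this operator with its adjoint gives
$\mathfrak b_n^2\le\mathfrak b_{n-1}^2+(c/\eta)\mathfrak t_n^2$. Summing the geometric series, $\mathfrak b_n\le C\mathfrak t_n$. So all the entries of $\ms T(i\eta)$ have
norm at most $Ct_{I_0}(\eta)$ on the sectors with at most $N+\eta$ particles.

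\subsection{Nested commutators}

Put $\eta_0=Y^{1/6}$ and $k=\lfloor\eta_0^{1/3}\rfloor$. Choose $k$ intervals in $[\eta_0,2\eta_0]$, of length $\eta_0/2k$ and at mutual distance at least $\eta_0/2k$. Take
$\eta_a$ in the $a$-th one. By \eqref{RTT}, the operator
\[
[\ms t(i\eta_k),[\dots[\ms t(i\eta_2),\ms T(i\eta_1)]\dots]]
\]
is a sum of at most $4^kk!$ monomials. Each monomial contains one entry of each $\ms T(i\eta_a)$, and has a coefficient of modulus at most $(2ck/\eta_0)^{k-1}$. Apply this
operator to $|I_0\rangle$ and use \eqref{zm}. With $\ms X_I=t_I/t_{I_0}$,
\begin{equation}\label{nest}
\sum_I\widetilde W_I\prod_{a=1}^k|1-\ms X_I(\eta_a)|^2\le C^k\big(k^2/\eta_0\big)^{2k-2}.
\end{equation}

We claim that if $T(I)>Y$, then the mean of $|1-\ms X_I|^2$ over each interval is at least $1/C$. Averaging \eqref{nest} then proves the proposition. Up to exponentially small
terms, $\log\ms X_I=\int\log(1+c/(\eta+iy))\,\dd\sigma_I(y)$.

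Consider first the real part. The function
\[
f=c^{-1}\eta^3\big(\log(1+c/\eta)-\log|1+c/(\eta+iy)|\big)
\]
is even, increasing in $|y|$, and tends to $y^2$ in $C^2$ on compact sets. Subtract a constant, so that $f^{\rm dr}(\pm q)=0$. Then $f^{\rm dr}$ is close to $e$ on compact sets
and bounded below by $1/C$ outside $[-2q,2q]$. By \eqref{lin},
\[
-\log|\ms X_I|\ge\eta^{-3}(T_1/C-C)-c/\eta .
\]
If $T_1\ge\eta_0^4$, then $|\ms X_I|\le1/2$ and the claim holds.

If $T_1<\eta_0^4$, then \eqref{T1} gives $|\ell'_+-\ell'_-|\ge\eta_0^6/C$. The $\eta$-derivative of $\arg(1+c/(\eta+iy))$ is odd in $y$ and has $C^1$ norm $O(\eta^{-2})$. On compact
sets it equals $2cy\eta^{-3}(1+o(1))$. By \eqref{lin},
\[
\partial_\eta\arg\ms X_I=c\,e'(q)\,(\ell'_+-\ell'_-)\,\eta^{-3}(1+o(1))+O(\eta^2).
\]
The first term is at least $\eta_0^3/C$ in modulus. So the argument is monotone and turns many times, at a speed that varies by a bounded factor. Hence $\Re\ms X_I\le0$ on a fixed
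fraction of each interval, and the claim holds again. \qed

\section{Three elementary lemmas}\label{a:el}

\begin{lemma}\label{l:sub}
Let $f$ be holomorphic on $|s|\le r$, with $|f|\le N^C$. If $|f|\le b$ on $\mc C$, where $b\ge1/N$, then $|f|\le2b$ on $|s|\le r/2$.
\end{lemma}

\Proof The function $\log|f|$ is subharmonic. Seen from $|s|\le r/2$, the two arcs omitted from $\mc C$ have harmonic measure $O(y_0/r)=O((\log N)^{-8})$. \qed

\begin{lemma}\label{l:nsp}
Let $f$ be supported in an interval $J$, with $|f^{(k)}|\le\mathfrak M\,k!^2w^{-k}$ for all $k$. Let $\varphi$ be real on $J$ and holomorphic within distance $w$ of it. Suppose that
$\mu\le|\varphi'|\le1/h$ there, with $\mu w\geq1$. Then
\[
\Big|h\sum_{a\in\mathbb Z}f(z_a)\,\ex{i\varphi(z_a)}\Big|\le C\,\mathfrak M\,|J|\,\exp\big(-(\mu w)^{1/2}/C\big).
\]
The same bound holds for the integral.
\end{lemma}

\Proof By Poisson summation, we have to sum over $l\in\mathbb Z$ the integrals with phase $\varphi-2\pi lz/h$. The derivative of this phase is at least $\mu\max(1,|l|)$ in modulus on the
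complex neighbourhood. Integrate by parts $k\ge2$ times and use Cauchy's estimates for its reciprocal. This gives the bound $\mathfrak M|J|\big(Ck^2/\mu w\max(1,|l|)\big)^k$. Take $k$ to be
a small multiple of $(\mu w)^{1/2}$. \qed

\begin{lemma}\label{l:glue}
Let $\mc V$ be spanned by finitely many functions $\ex{i\om\tau}\tau^{-\alpha}\log^j\tau$, with $\om$ and $\alpha$ real. Assume that this family is closed under lowering $j$. Suppose that, for
all large $X$, a function $f$ lies within $O(X^{-M})$ of an element of $\mc V$ on $[X,4X]$. Then $f=f_0+O(\tau^{-M+2})$ for some $f_0\in\mc V$.
\end{lemma}

\Proof Consider on $[2,4]$ the functions $\ex{i\om Xy}y^{-\alpha}\log^jy$. By the Riemann--Lebesgue lemma, their Gram matrix tends to an invertible block diagonal matrix as $X\to\infty$. The
approximants for $X$ and $2X$ differ by $O(X^{-M})$ on $[2X,4X]$. Their coefficients of exponent $\alpha$ therefore differ by $O(X^{\alpha-M+1/2})$.

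Let $X$ run through the powers of $2$. If $\alpha\le M-1$, the coefficient converges at this rate. If $\alpha>M-1$, it is $O(X^{\alpha-M+1})$, and the term can be dropped. \qed

\end{document}
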